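\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]

\newtheorem{innercustomthm}{Theorem}
\newenvironment{nnumthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FA}{\mathfrak A}
\newcommand{\FB}{\mathfrak B}
\newcommand{\FC}{\mathfrak C}
\newcommand{\FD}{\mathfrak D}
\newcommand{\FF}{\mathfrak F}
\newcommand{\FM}{\mathfrak M}
\newcommand{\FQ}{\mathfrak Q}
\newcommand{\FR}{\mathfrak R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
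\newcommand{\CH}{\mathcal H}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{On strongly clean operator algebras and the Kurosh problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47L40, Secondary 16E50, 16U99, 46L05, 46L10}
\keywords{Kurosh problem; Regular rings; Strongly clean rings; Von Neumann algebras; Projections}

\begin{abstract}
An algebra is called \textit{algebraic} if each of its elements is a root of a nonzero polynomial. Algebraic $*$-algebras of bounded operators are von Neumann regular, strongly clean and $*$-clean. Mori asked whether every regular $*$-algebra of bounded operators is locally finite-dimensional. In this paper, we give a negative answer: three projections generate a dense, simple, algebraic $*$-subalgebra of the CAR algebra. We also show that the Kurosh problem has a positive answer inside a von Neumann algebra exactly when that algebra is strongly clean. The same method gives, over every field, an infinite-dimensional simple algebraic algebra with two generators.
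\end{abstract}

\maketitle

\section{Introduction}

Regular rings go back to von Neumann \cite{vN36}, who used them as coordinate rings for continuous geometries. A unital ring is \textit{regular} if the equation $TST=T$ has a solution $S$ for each element $T$, and \textit{unit-regular} if $S$ can always be taken invertible; see \cite{G91}. Additive counterparts of these notions come from the work of Nicholson \cite{N77,N99}. A ring is \textit{clean} if each element is an idempotent plus an invertible element, and \textit{strongly clean} if the two summands can be chosen to commute. Following Va\v{s} \cite{V10}, a ring with involution is \textit{$*$-clean} if the idempotent can be chosen to be a projection. The algebra $M_n(\C)$ has all these properties, and each of them can be traced to the fact that a matrix satisfies a polynomial equation.

\begin{definition}
An algebra over a field $F$ is called \textit{algebraic} if each of its elements is a root of a nonzero polynomial over $F$. It is called \textit{locally finite} if its finitely generated subalgebras are finite-dimensional.
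\end{definition}

For closed algebras of operators, much is now known. Kaplansky \cite{K48} proved that regular Banach algebras are finite-dimensional. Working on a question of Lam, Cui, Huang, Wu, Yuan and Zhang \cite{CHWYZ22} proved that finite von Neumann algebras and separable infinite factors are clean. They also proved that a von Neumann algebra is strongly clean if and only if it is a finite direct sum of algebras of type I$_n$ with $n<\infty$. Recently, Cui, Ma and Yuan \cite{CMY26} settled Lam's question by showing that a unital C$^*$-algebra is clean if and only if it has real rank zero, and they characterized the $*$-clean C$^*$-algebras as well.

Thus regularity and strong cleanness are severe finiteness conditions on a von Neumann algebra. They are much less restrictive for $*$-algebras of operators that are not closed. For example, the CAR algebra is by definition the norm closure of the increasing union $\bigcup_k M_{2^k}(\C)$, and this union is regular and strongly clean. More generally, every algebraic $*$-algebra of bounded operators is unit-regular, strongly clean and $*$-clean (see Lemma \ref{lem:properties}). The obvious examples are all locally finite. In his study of regular $*$-algebras of bounded operators, which he calls R$^*$-algebras, Mori \cite[Question 9.1]{M23} asked whether there are any others.

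\begin{question}\label{que:mori}
Is every regular $*$-algebra of bounded operators on a complex Hilbert space locally finite?
\end{question}

A counterexample was proposed in \cite{H24}. However, that algebra contains the unilateral shift $S$, and $I-S$ does not have closed range, so the algebra is not regular.

Question \ref{que:mori} is an operator version of the problem of Kurosh \cite{K41}: is every algebraic algebra locally finite? The answer is yes for algebras with a polynomial identity, by a theorem of Kaplansky \cite{K50}, and for group algebras in characteristic zero, by a theorem of Herstein (see \cite{P77}). Golod \cite{G64} showed that the answer is no in general. His examples are nil, whereas a $*$-algebra of operators has no nonzero nil ideal. Later work sought examples further from the radical case. Bell and Small \cite{BS02} constructed finitely generated primitive ones, and Smoktunowicz \cite{S02} constructed simple nil algebras over countable fields, which cannot be finitely generated. We refer to \cite{S06,BSS12} for this circle of problems, which includes the following one.

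\begin{question}\label{que:kurosh}
Let $F$ be a field. Is every finitely generated simple algebraic $F$-algebra finite-dimensional?
\end{question}

The recent preprint \cite{O26} constructs a countable division ring of characteristic zero that is algebraic, two-generated and infinite-dimensional over its center. This answers Question \ref{que:kurosh} for one countable field. No division ring can serve over an algebraically closed field or a finite field, and we know of no earlier counterexample over such a field, or over an uncountable one.

We answer both questions in the negative. Over $\C$, a single example does so.

\begin{theorem}\label{thm:CAR}
There are three projections in the CAR algebra which generate a norm dense $*$-subalgebra $\FA$ such that $M_n(\FA)$ is algebraic for every $n$. The algebra $\FA$ is infinite-dimensional, simple, unit-regular, strongly clean and $*$-clean.
\end{theorem}

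Passing to an irreducible representation or to the trace representation, we see that $\mathcal B(\ell^2)$ and the hyperfinite II$_1$ factor contain weakly dense copies of $\FA$. Next, we determine the von Neumann algebras in which the Kurosh problem has a positive answer. They turn out to be the algebras characterized in \cite[Theorem 1.1]{CHWYZ22}.

\begin{theorem}\label{thm:vN}
For a von Neumann algebra $\FM$, the following statements are equivalent:
\begin{enumerate}
\item $\FM$ is strongly clean.
\item Every algebraic subalgebra of $\FM$ is locally finite.
\item Every algebraic subalgebra of $\FM$ generated by three projections is finite-dimensional.
\end{enumerate}
\end{theorem}

Without the involution, our construction works over any field.

\begin{theorem}\label{thm:fields}
Over every field there is an infinite-dimensional simple unital algebra $\FA$, generated by two elements, such that $M_n(\FA)$ is algebraic for every $n$.
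\end{theorem}

The three theorems have a common source. Let $\FB$ be the algebra freely generated by a few idempotents. Given a finite-dimensional subspace of $\FB$, we construct a \textit{surjection} $\FB\to M_N(\FB)$ under which every element of the subspace becomes algebraic. Since the target is a matrix algebra over $\FB$, this step can be repeated, and the matrix units that accumulate keep every nonzero quotient of the limit infinite-dimensional.

Some of the ingredients have well-known relatives. Lemma \ref{lem:fock} is an analogue of Golod's non-nilpotent algebras in which any $m$ elements generate a nilpotent subalgebra \cite{G68}. We use the canonical anticommutation relations in place of the Golod--Shafarevich inequality. Storing many generators in one row of a matrix, as in Lemma \ref{lem:row}, is familiar from the affinization method used in \cite{BS02}, and the self-adjoint form of this device is Naimark's dilation. Maps from an algebra into matrices over itself are iterated in Bartholdi's work on branch algebras \cite{B06}.

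Section \ref{sec:aux} collects three elementary lemmas. In Section \ref{sec:pencils}, we construct the surjections $\FB\to M_N(\FB)$. We iterate them in Section \ref{sec:simple} and prove Theorem \ref{thm:fields}. Theorems \ref{thm:CAR} and \ref{thm:vN} are proved in Section \ref{sec:operators}, and Section \ref{sec:questions} contains some remarks and open questions. Our reference for operator algebras is \cite{KR97}.

\section{Auxiliary results}\label{sec:aux}

The results of this section are standard, and we include their short proofs. Throughout, $F$ is a field. Algebras, subalgebras and homomorphisms are unital unless we say otherwise, and $I$ denotes the identity. We identify $M_n(\FA)$ with $M_n(F)\otimes\FA$, apply homomorphisms to matrices entrywise, and write $e_{ij}$ for the matrix units. For a vector space $\CW$ over $F$ and an extension field $K$, we put $\CW_K=K\otimes_F\CW$.

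\begin{lemma}\label{lem:properties}
Let $\FA$ be an algebraic $*$-subalgebra of a unital C$^*$-algebra $\FC$. Then $\FA$ is unit-regular, strongly clean and $*$-clean. If $\FC$ is simple and $\FA$ is dense in $\FC$, then $\FA$ is simple.
\end{lemma}

\begin{proof}
Let $T\in\FA$. Since $T^*T$ has finite spectrum, there is a real polynomial $f$ with $f(\lambda)=\lambda^{-1}$ at each nonzero point $\lambda$ of this spectrum. Then $S=f(T^*T)T^*$ satisfies $TST=T$, and $TS$ is a projection with $TS\FA=T\FA$. In particular, $\FA$ is regular. Algebraic algebras are strongly $\pi$-regular, so they have stable range one \cite{A96}. A regular ring of stable range one is unit-regular \cite[Proposition 4.12]{G91}.

The finite-dimensional commutative algebra $\C[T]$ contains an idempotent $Q$ such that $TQ$ is nilpotent and $T(I-Q)$ is invertible in $(I-Q)\C[T]$. Hence $T-Q$ is invertible, and $\FA$ is strongly clean. Let $P\in\FA$ be a projection with $P\FA=Q\FA$. Left multiplication by $T-P$ acts as $T-I$ on $Q\FA$ and as $T$ on $\FA/Q\FA$. Both maps are bijective, so $T-P$ is invertible. Thus $\FA$ is $*$-clean.

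Under the last hypothesis, a nonzero ideal of $\FA$ is dense in $\FC$, so it contains some $T$ with $\|I-T\|<1$. As $T$ is algebraic, $T^{-1}\in\C[T]\subseteq\FA$. Therefore the ideal is $\FA$.
\end{proof}

Let $t$ be an indeterminate. For an $F$-algebra $\FA$, the algebra $\FA_{F(t)}$ is obtained from $\FA[t]$ by inverting the nonzero elements of $F[t]$. We regard it as a subalgebra of the algebra $\FA((t))$ of formal Laurent series.

\begin{lemma}\label{lem:resolvent}
Let $T\in\FA$. If $I-tT$ is invertible in $\FA_{F(t)}$, then $T$ is algebraic.
\end{lemma}

\begin{proof}
The inverse is $\sum_{j\geq0}t^jT^j$. Hence there is a nonzero $f=\sum_{i=0}^d a_it^i\in F[t]$ such that $f\sum_j t^jT^j$ is a polynomial in $t$. For large $r$, its coefficient of $t^r$ gives $\sum_{i=0}^d a_iT^{r-i}=0$.
\end{proof}

From now on, $\FB$ denotes the universal $F$-algebra generated by $g$ idempotents $E_1,\dots,E_g$. We shall take $g=5$ over a general field, and $g=3$ when we work with operators. Put $E_0=I$, and let $\FB_\ell$ be the linear span of the products of $\ell$ factors from $\{E_0,\dots,E_g\}$. A \textit{pencil of size $n$} is an element of $M_n(\FB_1)$, that is, a sum $\sum_{j=0}^gA_j\otimes E_j$ with $A_j\in M_n(F)$. The next lemma is a form of the usual linearization trick.

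\begin{lemma}\label{lem:linearization}
For all $r,\ell\geq1$ there is an integer $n$ with the following property. If a homomorphism $\varphi\colon\FB\to\FR$ sends every pencil of size $n$ to an algebraic element, then it sends every element of $M_r(\FB_\ell)$ to an algebraic element.
\end{lemma}

\begin{proof}
An $a\times b$ matrix over $\FB_\ell$, $\ell\geq2$, can be written as $\sum_{j=0}^gT_jE_j$, where the $T_j$ are matrices over $\FB_{\ell-1}$. It is therefore the product of an $a\times b(g+1)$ matrix over $\FB_{\ell-1}$ and a $b(g+1)\times b$ matrix over $\FB_1$. Let $q=r(g+1)^{\ell-1}$ and $T\in M_r(\FB_\ell)$. Repeating this factorization and adding zero rows and columns, we obtain pencils $L_1,\dots,L_\ell$ of size $q$ with $L_1\cdots L_\ell=T\oplus0$.

Let $L$ be the pencil of size $n=\ell q$ whose $(i,i+1)$ block is $L_i$, with indices taken modulo $\ell$, and whose other blocks are zero. Then $L^\ell$ is block diagonal with first block $T\oplus0$. If $\varphi(L)$ is algebraic, then so are $\varphi(L)^\ell$ and $\varphi(T)$.
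\end{proof}

\section{Pencils become algebraic in a matrix quotient}\label{sec:pencils}

In this section, we construct surjections $\FB\to M_N(\FB)$ that make all pencils of a given size algebraic. The first step is to find a generating subspace of a matrix algebra over $\FB$ in which a few elements never generate much.

\begin{lemma}\label{lem:fock}
For every $m\geq1$ there are a power of two $d$ and a finite-dimensional subspace $\CW$ of $\FQ:=M_d(\FB)$ such that:
\begin{enumerate}
\item $I\in\CW$, and $\CW$ generates $\FQ$ as an algebra;
\item for every extension field $K$ of $F$, any $m$ elements of $\CW_K$ lie in a finite-dimensional $K$-subalgebra of $\FQ_K$.
\end{enumerate}
If $F=\C$ and $\FB$ carries the involution with $E_j^*=E_j$, then $\CW$ is self-adjoint.
\end{lemma}

\begin{proof}
Let $G=g(m+1)$, and let $\Lambda=\bigoplus_{a=0}^G\Lambda^a$ be the exterior algebra of $F^G$. Its standard basis identifies $\End(\Lambda)$ with $M_d(F)$, where $d=2^G$. Let $C_i$ be left exterior multiplication by the $i$-th basis vector of $F^G$, and let $C_i'$ be its transpose. These operators satisfy
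\begin{align*}
C_i^2=C_i'^2=0,\qquad C_iC_j+C_jC_i=C_i'C_j'+C_j'C_i'=0,\qquad C_iC_j'+C_j'C_i=\delta_{ij}I.
\end{align*}
They generate $\End(\Lambda)$. Indeed, $\prod_iC_i'C_i$ is the coordinate projection onto $\Lambda^0$, and multiplying it by the $C_i$ on the left and by the $C_i'$ on the right gives all matrix units up to sign. Let $\CV$ be the linear span of the $C_i$ and the $C_i'$.

For $1\leq j\leq g$, let $\Pi_j$ be the coordinate projection of $\Lambda$ onto $\Lambda^{j(m+1)}\neq0$, and put
\begin{align*}
\CD_j=\Pi_j\End(\Lambda)\Pi_j\otimes\Span\{I,E_j\}.
\end{align*}
Since $E_j^2=E_j$, the finite-dimensional space $\CD_j$ is closed under multiplication. We identify $\End(\Lambda)$ with $\End(\Lambda)\otimes I$ and define
\begin{align*}
\CW=FI+\CV+\CD_1+\dots+\CD_g .
\end{align*}
The algebra generated by $\CW$ contains $\End(\Lambda)$ and each $\Pi_j\otimes E_j$, hence each $I\otimes E_j$. This proves (1). The last assertion of the lemma is clear from the definition of $\CW$.

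To prove (2), take $m$ elements of $\CW_K$. Write the $l$-th one as the sum of a scalar, an element $V_l\in\CV_K$, and elements of the spaces $(\CD_j)_K$. Let $\CC$ be the $K$-algebra generated by $V_1,\dots,V_m$. By the relations above, $V_l^2$ and $V_kV_l+V_lV_k$ are scalars. Therefore $\CC$ is spanned by $I$ and the products $V_{l_1}\cdots V_{l_q}$ with $l_1<\dots<l_q$. Each such product has at most $m$ factors, and each factor changes degrees in $\Lambda_K$ by $\pm1$. Consequently,
\begin{align*}
\Pi_i\,\CC\,\Pi_j=0,\qquad i\neq j.
\end{align*}
It follows that $(\CD_i)_K\,\CC\,(\CD_j)_K$ is zero if $i\neq j$, and it is contained in $(\CD_j)_K$ if $i=j$. Hence the finite-dimensional space
\begin{align*}
\CC+\sum_{j=1}^g\Span\big(\CC\,(\CD_j)_K\,\CC\big)
\end{align*}
is a subalgebra of $\FQ_K$. It contains the $m$ given elements.
\end{proof}

The second step places all of $\CW$ inside a single idempotent. A pencil of size $n$ then involves $\CW$ only through an $n\times n$ Schur complement, however large $\CW$ is.

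\begin{lemma}\label{lem:row}
Let $n\geq1$, and let $\CW\subseteq\FQ$ be given by Lemma \ref{lem:fock} for $m=n^2$. Let $P_1,\dots,P_{g-1}$ be idempotents in $M_D(F)$. Let $X$ be a column of length $D$ with entries in $F$, and let $Y$ be a row of length $D$ with entries in $\CW$ such that $YX=I$. Then the formulas
\begin{align*}
\psi(E_j)=P_j\otimes I\quad(1\leq j<g),\qquad \psi(E_g)=XY
\end{align*}
define a homomorphism $\psi\colon\FB\to M_D(\FQ)$, and $\psi(L)$ is algebraic for every pencil $L$ of size $n$.
\end{lemma}

\begin{proof}
Since $YX=I$, the matrix $XY$ is an idempotent, so $\psi$ is well defined. Let $L=\sum_{j=0}^gA_j\otimes E_j$ and $T=\psi(L)$. Then $T=T_0+UV$, where
\begin{align*}
T_0=A_0\otimes I_D+\sum_{j=1}^{g-1}A_j\otimes P_j,\qquad U=A_g\otimes X,\qquad V=I_n\otimes Y.
\end{align*}
Here $T_0$ and $U$ are matrices over $F$, of sizes $nD\times nD$ and $nD\times n$, and $V$ is an $n\times nD$ matrix with entries in $\CW$.

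Let $K=F(t)$. The matrix $R=(I-tT_0)^{-1}$ has entries in $K\cap F[[t]]$, and
\begin{align}\label{equ:factor}
I-tT=(I-tT_0)(I-tRUV).
\end{align}
Consider the $n\times n$ matrix
\begin{align*}
S=I_n-tVRU.
\end{align*}
Since $RU$ is a matrix over $K$, the $n^2$ entries of $S$ belong to $\CW_K$. By Lemma \ref{lem:fock}, there is a finite-dimensional $K$-subalgebra $\FF$ of $\FQ_K$ with $S\in M_n(\FF)$. On the other hand, $S\in I_n+tM_n(\FQ[[t]])$, so $S$ is invertible in $M_n(\FQ((t)))$. Thus $S$ is not a zero-divisor in the finite-dimensional algebra $M_n(\FF)$, and so it is invertible there.

It follows that $I-tRUV$ has the inverse $I+tRUS^{-1}V$ in $M_{nD}(\FQ_K)$. By \eqref{equ:factor}, $I-tT$ is invertible in $M_{nD}(\FQ_K)$. Lemma \ref{lem:resolvent} now shows that $T$ is algebraic.
\end{proof}

It remains to choose the data in Lemma \ref{lem:row} so that $\psi$ is surjective.

\begin{proposition}\label{prop:step}
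Let $g=5$. For every $n$ there are $N\geq2$ and a surjective homomorphism $\varphi\colon\FB\to M_N(\FB)$ which sends every pencil of size $n$ to an algebraic element.
\end{proposition}

\begin{proof}
Take $\CW\subseteq\FQ=M_d(\FB)$ as in Lemma \ref{lem:row}, and fix an even integer $D\geq\dim\CW$. Let $U\in M_D(F)$ be the cyclic shift, and let $P=\sum_{i\text{ odd}}e_{ii}$. Then $UP=(I-P)U$, so $PUP=0$ and $UP+PU=U$. Hence
\begin{align*}
P_1=P,\qquad P_2=P+UP,\qquad P_3=P+PU,\qquad P_4=e_{11}
\end{align*}
are idempotents. The algebra they generate contains $U$ and $e_{11}$, so it is $M_D(F)$.

Let $X$ be the first standard basis vector of $F^D$, and let $Y=(I,W_2,\dots,W_D)$ be a row whose entries span $\CW$. Let $\varphi$ be the homomorphism given by Lemma \ref{lem:row}. Its range contains $M_D(F)\otimes I$ and the matrix $XY$, whose first row is $Y$. Therefore the range contains $I\otimes\CW$, and it equals $M_D(\FQ)=M_{Dd}(\FB)$.
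\end{proof}

Now let $F=\C$ and $g=3$, and give $\FB$ the involution with $E_j^*=E_j$. Through the symmetries $2E_j-I$, the $*$-algebra $\FB$ is the group algebra of $\Z_2*\Z_2*\Z_2$. It is thus a dense $*$-subalgebra of the full group C$^*$-algebra $\overline{\FB}$, which is the universal unital C$^*$-algebra generated by three projections. Norms and positivity of matrices over $\FB$ always refer to $\overline{\FB}$.

\begin{proposition}\label{prop:star_step}
Let $F=\C$ and $g=3$. For every $n$ and every $\varepsilon>0$, there are a power of two $N\geq2$ and a surjective $*$-homomorphism $\varphi\colon\FB\to M_N(\FB)$ such that:
\begin{enumerate}
\item $\varphi$ sends every pencil of size $n$ to an algebraic element;
\item $\dist\big(\varphi(E_j),M_N(\C)\otimes I\big)<\varepsilon$ for $j=1,2,3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\CW\subseteq\FQ=M_d(\FB)$ as in Lemma \ref{lem:row}. Choose self-adjoint contractions $H_1,\dots,H_r$ that span $\CW$. By allowing some of them to be zero, we may assume that $r$ is a power of two. Let $s=2r$ and $0<\delta<1$, and put
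\begin{align*}
W_{2i-1}=\frac{I+\delta H_i}{s},\qquad W_{2i}=\frac{I-\delta H_i}{s},\qquad 1\leq i\leq r.
\end{align*}
The elements $W_1,\dots,W_s$ span $\CW$, have sum $I$, and are positive and invertible. They are algebraic by Lemma \ref{lem:fock}, so they have finite spectra. Hence $W_i^{-1}$, $W_i^{1/2}$ and $W_i^{-1/2}$ are polynomials in $W_i$ and belong to $\FQ$.

Let $D=2s$, and let $\FD=\bigoplus_{i=1}^sM_2(\C)$ be the block diagonal subalgebra of $M_D(\C)$. We write $G_i$ for the unit of the $i$-th block and $\xi_i\in\C^D$ for the first basis vector of that block. Choose distinct $\lambda_1,\dots,\lambda_s\in(0,1)$, and consider the projections
\begin{align*}
P_1=\bigoplus_{i=1}^s\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
P_2=\bigoplus_{i=1}^s\begin{pmatrix}\lambda_i&\sqrt{\lambda_i(1-\lambda_i)}\\ \sqrt{\lambda_i(1-\lambda_i)}&1-\lambda_i\end{pmatrix}.
\end{align*}
Each $\xi_i\xi_i^*$ is a polynomial in $P_1P_2P_1=\sum_i\lambda_i\xi_i\xi_i^*$, and $(I-P_1)P_2\xi_i\xi_i^*$ is a nonzero multiple of an off-diagonal matrix unit of the $i$-th block. Thus $P_1$ and $P_2$ generate $\FD$. Let
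\begin{align*}
X=\sum_{i=1}^s\xi_i\otimes I,\qquad Y=\sum_{i=1}^s\xi_i^*\otimes W_i.
\end{align*}
Then $YX=\sum_iW_i=I$, and Lemma \ref{lem:row} gives a homomorphism $\psi\colon\FB\to M_D(\FQ)$.

We claim that $\psi$ is surjective. Its range $\FR$ contains $\FD\otimes I$ and $XY=\sum_{i,j}\xi_i\xi_j^*\otimes W_j$, so it contains every $\xi_i\xi_j^*\otimes W_j$. As $W_j^{-1}$ is a polynomial in $W_j$, we have $\xi_j\xi_j^*\otimes W_j^{-1}\in\FR$. Hence $\xi_i\xi_j^*\otimes I\in\FR$ for all $i$ and $j$. Together with $\FD\otimes I$, these elements generate $M_D(\C)\otimes I$. Therefore $\FR$ also contains every $I\otimes W_j$, and $\FR=M_D(\FQ)$.

The element $Z=\sum_iG_i\otimes W_i^{1/2}$ is invertible in $M_D(\FQ)$ and commutes with $\FD\otimes I$. Define $\varphi(T)=Z\psi(T)Z^{-1}$ for $T\in\FB$. Then $\varphi$ maps $\FB$ onto $M_N(\FB)$, where $N=Dd$ is a power of two, and $\varphi$ satisfies (1). Moreover,
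\begin{align*}
\varphi(E_1)=P_1\otimes I,\qquad\varphi(E_2)=P_2\otimes I,\qquad
\varphi(E_3)=\sum_{i,j=1}^s\xi_i\xi_j^*\otimes W_i^{1/2}W_j^{1/2}.
\end{align*}
These elements are self-adjoint, so $\varphi$ is a $*$-homomorphism. As $\delta\to0$, each $W_i^{1/2}$ converges in norm to $s^{-1/2}I$, while $s$ and $N$ stay fixed. Thus (2) holds when $\delta$ is small enough.
\end{proof}

\section{Simple algebraic algebras need not be locally finite}\label{sec:simple}

We now iterate the surjections of Section \ref{sec:pencils}. Given homomorphisms $\varphi_k\colon\FB\to M_{N_k}(\FB)$ for $k\geq1$, we put $D_0=1$, $\Phi_0=\id$, and
\begin{align*}
D_k=D_{k-1}N_k,\qquad \Phi_k=(\id_{M_{D_{k-1}}(F)}\otimes\varphi_k)\circ\Phi_{k-1}\colon\FB\to M_{D_k}(\FB).
\end{align*}

\begin{lemma}\label{lem:tower}
Assume that $g=5$, or that $F=\C$ and $g=3$. The homomorphisms $\varphi_k$ can be chosen so that:
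\begin{enumerate}
\item $N_k\geq2$ and $\Phi_k$ is surjective for every $k$;
\item for every square matrix $T$ over $\FB$, there is a nonzero $f\in F[t]$ such that $f(\Phi_k(T))=0$ for all large $k$.
\end{enumerate}
If $F=\C$ and $g=3$, we can arrange in addition that:
\begin{enumerate}
\item[(3)] each $\varphi_k$ is a $*$-homomorphism, each $N_k$ is a power of two, and
\begin{align*}
\dist\big(\Phi_k(E_j),M_{D_k}(\C)\otimes I\big)<1/k,\qquad j=1,2,3.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Phi_{k-1}$ has been constructed. Since $\FB_k$ is finite-dimensional, there is $\ell$ with $\Phi_{k-1}(\FB_k)\subseteq M_{D_{k-1}}(\FB_\ell)$. Let $n$ be given by Lemma \ref{lem:linearization} for this $\ell$ and $r=kD_{k-1}$. Choose $\varphi_k$ for this $n$ by Proposition \ref{prop:step} or Proposition \ref{prop:star_step}. Then (1) holds, and $\Phi_k(T)$ is algebraic for every $T\in M_k(\FB_k)$.

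After zero rows and columns are added, any square matrix $T$ over $\FB$ belongs to some $M_k(\FB_k)$. A polynomial that annihilates $\Phi_k(T)$ also annihilates $\Phi_l(T)$ for every $l\geq k$. This proves (2).

For (3), we still have to choose $\varepsilon\leq1$ in Proposition \ref{prop:star_step}. Write the entries of the matrices $\Phi_{k-1}(E_j)$ as noncommutative polynomials in $E_1,E_2,E_3$. Substituting the projections $\varphi_k(E_i)$ into these polynomials gives $\Phi_k(E_j)$. Substituting instead elements of $M_{N_k}(\C)\otimes I$ at distance less than $\varepsilon$ from the $\varphi_k(E_i)$ gives an element of $M_{D_k}(\C)\otimes I$. The two results differ in norm by at most $c\varepsilon$, where $c$ depends only on the polynomials and on $D_{k-1}$. We take $\varepsilon$ so small that $c\varepsilon<1/k$.
\end{proof}

Theorem \ref{thm:fields} follows by passing to a simple quotient.

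\begin{nnumthm}{1.3}
Over every field there is an infinite-dimensional simple unital algebra $\FA$, generated by two elements, such that $M_n(\FA)$ is algebraic for every $n$.
\end{nnumthm}

\begin{proof}
Apply Lemma \ref{lem:tower} with $g=5$. The kernels of the $\Phi_k$ form an increasing sequence of proper ideals of $\FB$. Let $\FA$ be the quotient of $\FB$ by a maximal ideal containing all of them. Then $\FA$ is simple, and every $M_n(\FA)$ is algebraic by Lemma \ref{lem:tower}(2).

Since $\Phi_k$ is surjective, $\FA$ is a quotient of $M_{D_k}(\FB)$. Hence $\FA\cong M_{D_k}(\FA_k)$ for a nonzero quotient $\FA_k$ of $\FB$. In particular, $\dim\FA\geq D_k^2\geq4^k$ for every $k$.

It remains to reduce the number of generators to two. Let $D=D_3\geq8$, and let $a_1,\dots,a_5$ generate $\FA_3$. Let $\FR$ be the subalgebra of $M_D(\FA_3)$ generated by
\begin{align*}
U=\sum_{i=1}^{D-1}e_{i,i+1},\qquad T=e_{D1}+\sum_{j=1}^5a_je_{D,j+1}.
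\end{align*}
It contains $TU^{D-1}=e_{DD}$, hence $U^{D-i}e_{DD}=e_{iD}$ and $Te_{j+1,D}=a_je_{DD}$. Moreover,
\begin{align*}
TU^{i-1}=e_{Di}+\sum_{j\leq\min(5,D-i)}(a_je_{DD})\,e_{D,i+j}.
\end{align*}
By descending induction on $i$, every $e_{Di}$ belongs to $\FR$. Thus $\FR=M_D(\FA_3)\cong\FA$.
\end{proof}

\section{Regular $*$-algebras of operators need not be locally finite}\label{sec:operators}

In this section, $F=\C$ and $g=3$, and we fix $*$-homomorphisms $\varphi_k$ satisfying all three conditions of Lemma \ref{lem:tower}.

\begin{nnumthm}{1.1}
There are three projections in the CAR algebra which generate a norm dense $*$-subalgebra $\FA$ such that $M_n(\FA)$ is algebraic for every $n$. The algebra $\FA$ is infinite-dimensional, simple, unit-regular, strongly clean and $*$-clean.
\end{nnumthm}

\begin{proof}
By the universal property of $\overline{\FB}$, each $\varphi_k$ extends to a unital $*$-homomorphism $\overline{\FB}\to M_{N_k}(\overline{\FB})$. Let $\FC$ be the C$^*$-inductive limit of the sequence
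\begin{align*}
\overline{\FB}\xrightarrow{\ \varphi_1\ }M_{D_1}(\overline{\FB})\xrightarrow{\ \id\otimes\varphi_2\ }M_{D_2}(\overline{\FB})\xrightarrow{\ \id\otimes\varphi_3\ }\cdots,
\end{align*}
and let $\pi_k\colon M_{D_k}(\overline{\FB})\to\FC$ be the canonical maps. Put $\FA=\pi_0(\FB)$. This $*$-algebra is generated by the three projections $\pi_0(E_j)$. Since $\Phi_k$ is surjective, $\FA=\pi_k(M_{D_k}(\FB))$ for every $k$, so $\FA$ is dense in $\FC$. By Lemma \ref{lem:tower}(2), every $M_n(\FA)$ is algebraic.

The algebras $\FC_k=\pi_k(M_{D_k}(\C)\otimes I)\cong M_{D_k}(\C)$ form an increasing sequence of unital $*$-subalgebras of $\FA$. In particular, $\FA$ is infinite-dimensional. By Lemma \ref{lem:tower}(3), the distance from $\pi_0(E_j)$ to $\FC_k$ is less than $1/k$. Therefore the closure of $\bigcup_k\FC_k$ contains the generators of $\FA$, and so it equals $\FC$. As the $D_k$ are powers of two tending to infinity, $\FC$ is the CAR algebra. The CAR algebra is simple, so Lemma \ref{lem:properties} gives the remaining assertions.
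\end{proof}

The CAR algebra does not embed in a finite von Neumann algebra of type I. For Theorem \ref{thm:vN}, we therefore need a second example, which comes from the same homomorphisms.

\begin{lemma}\label{lem:RFD}
The von Neumann algebra $\bigoplus_{k=1}^\infty M_{D_k}(\C)$ contains three projections which generate an infinite-dimensional algebraic algebra.
\end{lemma}

\begin{proof}
Let $\chi\colon\FB\to\C$ be the character with $\chi(E_j)=0$ for $j=1,2,3$. Then $\rho_k=(\id\otimes\chi)\circ\Phi_k$ is a $*$-homomorphism of $\FB$ onto $M_{D_k}(\C)$. Let $\rho=\bigoplus_k\rho_k$. The algebra $\rho(\FB)$ is generated by three projections, and it is infinite-dimensional because it maps onto every $M_{D_k}(\C)$.

Let $T\in\FB$. By Lemma \ref{lem:tower}(2), one nonzero polynomial annihilates all but finitely many of the matrices $\rho_k(T)$. Its product with the minimal polynomials of the remaining ones annihilates $\rho(T)$.
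\end{proof}

\begin{nnumthm}{1.2}
For a von Neumann algebra $\FM$, the following statements are equivalent:
\begin{enumerate}
\item $\FM$ is strongly clean.
\item Every algebraic subalgebra of $\FM$ is locally finite.
\item Every algebraic subalgebra of $\FM$ generated by three projections is finite-dimensional.
\end{enumerate}
\end{nnumthm}

\begin{proof}
By \cite[Theorem 1.1]{CHWYZ22}, statement (1) holds if and only if $\FM$ is a finite direct sum of algebras of type I$_n$ with $n<\infty$.

(1) $\Rightarrow$ (2): The algebra $\FM$ is a finite direct sum of matrix algebras over commutative algebras, so it satisfies a polynomial identity. An algebraic algebra with a polynomial identity is locally finite \cite{K50}.

(2) $\Rightarrow$ (3): This is immediate.

(3) $\Rightarrow$ (1): Assume that (1) fails. We claim that $\FM$ contains mutually orthogonal nonzero projections $G_{k,i}$, for $k\geq1$ and $1\leq i\leq D_k$, such that $G_{k,i}\sim G_{k,1}$. If $\FM$ has a nonzero properly infinite summand, this follows by repeated use of \cite[Lemma 6.3.3]{KR97}. If it has a nonzero summand of type II$_1$, it follows from \cite[Lemma 6.5.6]{KR97}. Otherwise, by the type decomposition \cite[Theorem 6.5.2]{KR97}, $\FM$ has nonzero summands of type I$_n$ for infinitely many finite $n$. We then choose the $k$-th family inside a summand of type I$_{n_k}$, where the $n_k\geq D_k$ are distinct. This proves the claim.

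Completing each family to a system of matrix units, we obtain an injective, possibly non-unital, $*$-homomorphism $\iota\colon\bigoplus_kM_{D_k}(\C)\to\FM$. With $\rho$ as in the proof of Lemma \ref{lem:RFD}, the subalgebra $\C I+\iota(\rho(\FB))$ of $\FM$ is algebraic, infinite-dimensional and generated by three projections. Thus (3) fails.
\end{proof}

\section{Questions and remarks}\label{sec:questions}

\begin{remark}
Three projections are needed in Theorems \ref{thm:CAR} and \ref{thm:vN}. For two projections $P$ and $Q$, the element $(P-Q)^2$ commutes with both, and the algebra they generate is spanned by $I$, $P$, $Q$ and $PQ$ over $\C[(P-Q)^2]$. It is therefore finite-dimensional as soon as it is algebraic.
\end{remark}

\begin{remark}
Unlike local finiteness, regularity of $*$-algebras of operators does not pass to tensor products. Let $\FA\subseteq\FC$ be as in the proof of Theorem \ref{thm:CAR}, with generating projections $P_1,P_2,P_3$, and put
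\begin{align*}
\Delta=\sum_{j=1}^3(P_j\otimes I-I\otimes P_j)^2\in\FA\otimes\FA^{\mathrm{op}}\subseteq\FC\otimes_{\min}\FC^{\mathrm{op}}.
\end{align*}
Each $\FC_k\otimes\FC_k^{\mathrm{op}}$ contains a nonzero projection $Q_k$ with $(S\otimes I-I\otimes S)Q_k=0$ for all $S\in\FC_k$. Since $\|\Delta Q_k\|\to0$, the element $\Delta$ is not invertible. Now represent $\FC$ on a Hilbert space $\CH$, and let $\FC\otimes_{\min}\FC^{\mathrm{op}}$ act faithfully on the Hilbert--Schmidt operators on $\CH$ by left and right multiplication. A vector in the kernel of $\Delta$ is a compact operator commuting with $\FC$. It must be zero, because $\FC$ has no finite-dimensional representation. Thus $\Delta$ does not have closed range, and $\FA\otimes\FA^{\mathrm{op}}$ is neither regular nor algebraic.
\end{remark}

The algebra in Theorem \ref{thm:CAR} is not locally finite, but its closure is still approximately finite-dimensional. Our method does not decide whether this always happens.

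\begin{question}
Is the norm closure of a finitely generated regular $*$-algebra of bounded operators always an AF algebra? Can such a $*$-algebra be weakly dense in a non-injective factor?
\end{question}

Over $\C$, regularity came from the positivity of the involution, which has no counterpart in the proof of Theorem \ref{thm:fields}.

\begin{question}
Can the algebra in Theorem \ref{thm:fields} be chosen regular over every field?
\end{question}

Finally, Theorem \ref{thm:vN} suggests a problem for C$^*$-algebras that complements the results of \cite{CMY26}.

\begin{question}
Which unital C$^*$-algebras are strongly clean? Is every algebraic $*$-subalgebra of a strongly clean C$^*$-algebra locally finite?
\end{question}

\end{document}
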